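\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
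\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\LG}{\mathrm{LG}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\gquot}{/\!\!/}

\title[Generalized cubic fourfolds]{Surjectivity of the period map for generalized cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Laza and Looijenga, the periods of cubic fourfolds with simple singularities fill the period space except for one divisor. We show that the period map becomes an isomorphism onto the whole period space once cubics are allowed to degenerate to certain Fano fourfolds of Gorenstein index two. These are complete intersections in a weighted cone over the Lagrangian Grassmannian $\LG(3,6)$. The same fourfolds give a moduli interpretation of each step from the GIT compactification to Looijenga's semi-toric compactification. We also classify the Fano degenerations of cubic fourfolds with simple and Wahl singularities: they are the normal members of our moduli space.
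\end{abstract}

\maketitle

\section{Introduction}

The periods of plane sextics with simple singularities miss a divisor in the period space of degree two K3 surfaces. The omission is easily repaired. The divisor parametrizes the unigonal surfaces, which lie with the double planes in one family of complete intersections in $\bP(1,1,1,2,3)$, and for this family the period map is bijective. For cubic fourfolds, the first half of this picture is known. The period map is injective by Voisin \cite{voisin}. Laza \cite{laza} and Looijenga \cite{looijengacubic} proved Hassett's conjecture that it identifies the moduli space $\calM$ of cubics with simple singularities with the complement in $\calD/\Gamma$ of a hyperplane arrangement $\calH_\infty$. In this paper we supply the second half. We place the cubics in a larger flat family of Fano fourfolds whose moduli space is all of $\calD/\Gamma$.

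\smallskip

The family is explicit. Let $x_0$ be a traceless symmetric $3\times3$ matrix of variables and $w$ one more variable, all of degree one. Let $y$ be a symmetric $3\times3$ matrix of variables of degree two. Given $\epsilon,\tau\in\bC$ and a cubic form $g(x_0,w)$, put $x=x_0+\epsilon wI$ and define $X\subset\bP(1^6,2^6)$ by
\begin{equation}\label{eqX}
x^\#=\tau y,\qquad y^\#=g\,x,\qquad xy=\tau g\,I,
\end{equation}
where $\#$ denotes the adjugate. We call $X$ a {\it generalized cubic fourfold} in the following three cases.
\begin{itemize}
\item[i)] $\tau\ne0$ and $f=\det x-\tau^2g$ is non-zero. Then $X$ is the cubic fourfold $f=0$, and every cubic arises in this way.
\item[ii)] $\tau=0$ and $\epsilon\neq0$. We say that $X$ is of {\it Veronese type}.
\item[iii)] $\tau=\epsilon=0$ and $g(0,1)\ne0$. We say that $X$ is of {\it unigonal type}.
\end{itemize}
In the last two cases we associate to $X$ the surface $S\subset\bP(1,1,1,2,3)$, with coordinates $v=(v_1,v_2,v_3)^T$, $w$ and $r$, given by
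\begin{equation}\label{eqS}
v^Tv=3\epsilon w,\qquad r^2=g(vv^T-\epsilon wI,\,w).
\end{equation}
Extending the terminology of \cite{laza}, we say that $X$ is of {\it Type I} if it is a cubic with at worst simple singularities, or if $\tau=0$ and $S$ has at worst simple singularities.

\begin{theorem}\label{mainthm1}
The generalized cubic fourfolds of Type I form a smooth separated Deligne--Mumford stack $\fF$, which is open in the moduli stack of Fano fourfolds. The period map for cubic fourfolds extends to an isomorphism
$$\calP:\calF\xrightarrow{\ \sim\ }\calD/\Gamma$$
on the coarse moduli space $\calF$ of $\fF$. The cubics, the fourfolds of Veronese type and the fourfolds of unigonal type correspond respectively to the points of $\calD$ that lie on none, exactly one, and more than one of the hyperplanes of $\calH_\infty$.
\end{theorem}

Unlike the determinantal cubic, which they replace, the new fourfolds carry their periods in their own cohomology (Proposition \ref{propcohomology}).

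\smallskip

Laza and Looijenga also describe the GIT compactification $\overline\calM$ of $\calM$ as a birational modification of the Baily--Borel compactification $(\calD/\Gamma)^*$. Our second result shows that this modification comes from a change of moduli problem. Following Laza--O'Grady \cite{lazaogrady}, for a rational number $\beta\in[0,1]$ let $\calM(\beta)$ be the $\Proj$ of the ring whose degree $k$ part consists of the automorphic forms of weight $k$ with poles of order at most $\beta k$ along $\calH_\infty$. Thus $\calM(0)=(\calD/\Gamma)^*$ and $\calM(1)=\overline\calM$. Recall that the period map is undefined on a curve $\chi\subset\overline\calM$, which passes through the point $\omega$ given by the determinantal cubic.

\begin{theorem}\label{mainthm2}
For every rational $\beta\in(0,1]$, the space $\calM(\beta)$ is the good moduli space of an open substack $\fG(\beta)$ of the smooth stack of generalized cubic fourfolds (see Table \ref{tablewalls}). The only wall in $(0,1)$ is $\beta=\frac13$:
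\begin{itemize}
\item[i)] for $\frac13<\beta<1$, $\calM(\beta)$ is the Kirwan blow-up $\widehat\calM$ of $\overline\calM$ at $\omega$;
\item[ii)] $\calM(\frac13)$ is obtained from $\widehat\calM$ by contracting the strict transform of $\chi$;
\item[iii)] for $0<\beta<\frac13$, $\fG(\beta)$ contains $\fF$, and $\calM(\beta)$ is Looijenga's semi-toric compactification $\widehat{\calD/\Gamma}$, the small modification of $(\calD/\Gamma)^*$ on which the divisor defined by $\calH_\infty$ is $\bQ$-Cartier and relatively ample.
\end{itemize}
\end{theorem}

The equations \eqref{eqX} are not an arbitrary choice. We say that a fourfold has a {\it Wahl singularity} at a point if its germ there is $\bC^2\times\frac1{n^2}(1,na-1)$, with $n\ge2$ and $a$ prime to $n$. These surface singularities are the quotient singularities that have a smoothing without rational vanishing cycles, so it is natural to allow them in addition to the simple ones.

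\begin{theorem}\label{mainthm3}
Let $X$ be a Fano fourfold that has a $\bQ$-Gorenstein smoothing to a cubic fourfold. Assume that each singular point of $X$ is an isolated rational hypersurface singularity or a Wahl singularity. Then $X$ is a cubic or a generalized cubic of Veronese type. In particular, the Fano degenerations of cubic fourfolds with simple and Wahl singularities are exactly the normal members of $\fF$.
\end{theorem}

The fourfolds of unigonal type, which occur in codimension two, are irreducible and semi-log-canonical but not normal. Theorem \ref{mainthm3} implies that they are forced on us by the fourfolds that occur in codimension one (Proposition \ref{propforced}). Likewise, Theorem \ref{mainthm2} cannot be extended to $\beta=0$ by adding irreducible fourfolds to the stack in iii) (Proposition \ref{propnobb}). We do not decide whether this can be done with reducible ones.

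\smallskip

The closest earlier results are those of Hassett \cite[\S4.4]{hassett} and Laza \cite[\S4]{laza} on the semistable reduction of degenerations to $\chi$. They fill in such a degeneration, one arc at a time, with a reducible fourfold, one of whose components is a quadric bundle. A fourfold of Veronese type is a contraction of this quadric bundle. Their fillings are parametrized by a twofold blow-up of $\overline\calM$, on which the period map contracts a divisor. The space $\calD/\Gamma$ also has an interpretation through symplectic fourfolds (Beauville--Donagi \cite{bd}, Huybrechts \cite{huybrechts}, van den Dries \cite{dries}), which concerns degenerations of the variety of lines instead of the cubic. For K3 surfaces of degree two and four, the analogues of Theorem \ref{mainthm2} are due to Shah \cite{shah}, Looijenga \cite{looijengacompact} and Ascher--DeVleming--Liu \cite{adl1,adl2}, the last using K-stability. The K-moduli space of cubic fourfolds is $\overline\calM$ (Liu \cite{liu}), so it does not contain the new fourfolds. Our proofs use the theorems of Laza and Looijenga and do not reprove them.

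\smallskip

Section \ref{sectprelim} recalls the results that we need. In section \ref{sectgeneralized} we observe that \eqref{eqX} is a complete intersection in a weighted cone over $\LG(3,6)$, in the spirit of Corti--Reid \cite{cortireid}. This gives flatness and shows that the family is closed under deformation. We then find two \'etale slices of the moduli stack, each of the form of a representation modulo a reductive group. In section \ref{sectperiods} we compare the periods of $X$ with those of $S$. Theorems \ref{mainthm1} and \ref{mainthm2} are proved in section \ref{sectproofs} by a variation of GIT in the two slices. Section \ref{sectwahl} contains the proof of Theorem \ref{mainthm3} and of the two complements mentioned above.

\subsection*{Notations and Conventions}
We work over $\bC$ and keep the notations $\calM$, $\overline\calM$, $\calD$, $\Gamma$, $\calH_\infty$, $\chi$, $\omega$ and $\zeta$ of \cite{laza}. A {\it Fano variety} is a projective semi-log-canonical (slc) variety with ample anticanonical divisor. Families of Fano varieties are $\bQ$-Gorenstein, that is, induced by deformations of the stack of local index one covers \cite[\S3]{hacking}. We write $J$ for the space of symmetric $3\times3$ matrices, $J_0$ for the traceless ones, and $u=(x_0,w)$ for the coordinates on $J_0\oplus\bC$.

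\section{Preliminary results}\label{sectprelim}

\subsection{The period map for cubic fourfolds}
The primitive cohomology of a cubic fourfold is $\Lambda_0=A_2\oplus E_8^{\oplus2}\oplus U^{\oplus2}$. A {\it long root} is a vector $\delta$ with $\delta^2=6$ and $\delta\cdot\Lambda_0\subset3\bZ$, and $\calH_\infty$ consists of the hyperplanes $\calD_\delta\subset\calD$ orthogonal to the long roots. They form one $\Gamma$-orbit. If $s_\delta$ is the reflection in $\delta$, then $-s_\delta\in\Gamma$, while $-1\notin\Gamma$ \cite[\S2.2]{laza}. Hence the stabilizer of a general point of $\calD_\delta$ is $\{1,-s_\delta\}$. The lattice $\delta^\perp\cong A_1\oplus E_8^{\oplus2}\oplus U^{\oplus2}$ is, up to sign, the primitive cohomology of a degree two K3 surface. This gives a finite map from the period space of these surfaces onto $\calH_\infty/\Gamma$.

An automorphic form of weight $k$ is a $\Gamma$-invariant function, homogeneous of degree $-k$, on the cone $\calD^\bullet\subset\Lambda_0\otimes\bC$ over $\calD$. For a cubic form $f(u)$ let $\eta_f$ be the residue of $\Omega/f^2$, where $\Omega$ is the standard homogeneous $5$-form. If the cubic is smooth, $\eta_f$ spans $H^{3,1}$ and defines a point of $\calD^\bullet/\Gamma$. In our coordinates, $\chi$ is the curve of closed orbits
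\begin{equation}\label{eqchi}
\det x_0+a_1w\tr(x_0^\#)+a_3w^3,\qquad (a_1:a_3)\in\bP(1,3),
\end{equation}
and $\omega$ is the point $(1:1)$, given by $\det(x_0+wI)$. The normal space to the orbit of $\det x$ is the space of ternary sextics, a cubic $g(x)$ having normal component $c(v)=g(vv^T)$ \cite[\S4.1.1]{laza}.

\begin{theorem}[Hassett, Laza, Looijenga]\label{thmknown}
\leavevmode
\begin{itemize}
\item[i)] The period map is an isomorphism $\calM\cong(\calD\setminus\calH_\infty)/\Gamma$. The rule $\Phi(f)=\phi(\eta_f)$ identifies the automorphic forms $\phi$ of weight $k$ with poles along $\calH_\infty$ with the $\SL(6)$-invariants $\Phi$ of degree $2k$.
\item[ii)] The period map extends to a morphism $\overline\calM\setminus\chi\to(\calD/\Gamma)^*$, and the preimage of $\calD/\Gamma$ is $\calM$.
\item[iii)] The boundary $\overline\calM\setminus\calM$ has dimension three. The point $\zeta\notin\chi$ given by the toric cubic $u_1u_2u_3+u_4u_5u_6$ lies on a three-dimensional component of it.
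\item[iv)] For general $g$, the limit period of $\det x-sg$ as $s\to0$ is the image in $\calH_\infty/\Gamma$ of the period of the double plane branched along $c=0$.
\end{itemize}
\end{theorem}

See \cite[Thm. 1.1, \S5.2]{laza} and \cite[Thm. 3.1]{looijengacubic} for i), \cite[Thm. 3.1, \S6.2]{laza} and \cite[Cor. C]{park} for ii), \cite[\S2.1]{laza} for iii), and \cite[\S4.4]{hassett} and \cite[\S4.2]{laza} for iv). The identification of line bundles in i) extends from $\calM$ to $\overline\calM\setminus\chi$ by normality. So ii) implies that the invariants attached to holomorphic automorphic forms have no common zero outside $\chi$. We also recall that semistable cubic fourfolds have canonical singularities (\cite{liu}, \cite[Thm. B]{park}).

\subsection{Degree two K3 surfaces}
For $\epsilon\ne0$, the surface \eqref{eqS} is a double plane $r^2=c(v)$. For $\epsilon=0$ and $g(0,1)\neq0$, it can be written as a unigonal surface
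$$r^2=w^3+aw+b\quad\text{in }\bP(1,1,4,6),$$
with $a$ and $b$ binary forms of degrees $8$ and $12$. We call $S$ {\it Shah semistable} if, in the first case, $c$ is semistable and has no triple conic in its orbit closure, or, in the second case, $(a,b)$ is semistable for $\SL(2)$.

\begin{theorem}[Shah]\label{thmshah}
\leavevmode
\begin{itemize}
\item[i)] The surfaces $S$ with simple singularities are the K3 surfaces with simple singularities and an ample class of degree two. They are Shah semistable, and their isomorphism classes correspond to stable orbits of $c$ or of $(a,b)$.
\item[ii)] A Shah semistable surface $S$ is slc. In a one-parameter smoothing of $S$, a generator of the relative dualizing sheaf generates the canonical extension of the Hodge bundle. The monodromy is finite if and only if $S$ has simple singularities.
\end{itemize}
\end{theorem}

We refer to \cite{shahinsignificant,shah} and to the account in \cite[\S\S1.2--1.4]{lazaksba}. The statement on the Hodge bundle holds because the total space has canonical singularities after every base change, so that it has the same relative canonical forms as a semistable model.

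\subsection{The Lagrangian Grassmannian}\label{sectlg}
The affine cone $C$ over $\LG(3,6)\subset\bP^{13}$ is the closure of the set of points $t\,(1,m,m^\#,\det m)$, with $m\in J$. In the coordinates $(t,x,y,z)\in\bC\oplus J\oplus J\oplus\bC$, its ideal is generated by the equations
$$x^\#=ty,\qquad y^\#=zx,\qquad xy=tz\,I$$
(see Iliev--Ranestad \cite{ir}). Its coordinate ring $A$ is Gorenstein of dimension $7$, and $C\setminus0$ is smooth. The group $\SL(3)$ acts on $C$ by $(x,y)\mapsto(\gamma x\gamma^T,\gamma^{-T}y\gamma^{-1})$. Translation of $m$ in the direction $n\in J$ gives the vector field
\begin{equation}\label{eqfield}
\partial_n(t,x,y,z)=\big(0,\ tn,\ (x+n)^\#-x^\#-n^\#,\ \tr(yn)\big).
\end{equation}
We need the following standard computation of cotangent cohomology (compare \cite{ci}).

\begin{lemma}\label{lemmabott}
$T^i(A,A)=0$ for $1\le i\le4$.
\end{lemma}
\begin{proof}
Since $A$ has depth $7$, we have $T^i(A,A)=H^i(C\setminus0,T_C)$ for $i\le5$. Let $Z=\LG(3,6)$. By the Euler sequence, it suffices to show that $\calO_Z(k)$ and $T_Z(k)$ have no cohomology in degrees $1,\dots,4$. For $\calO_Z(k)$ this is the Cohen--Macaulay property. The bundle $T_Z(k)$ is homogeneous and irreducible, with highest weight $(k+2,k,k)$. Adding the half sum of the positive roots gives $(k+5,k+2,k+1)$. This weight is dominant for $k\ge0$ and singular for $k=-1,-2,-3,-5$. It has index $5$ for $k=-4$ and index $6$ for $k\le-6$. The claim follows from Bott's theorem.
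\end{proof}

\subsection{Good moduli spaces}\label{sectgms}
We use three facts about good moduli spaces \cite{alper} of stacks of finite type with affine diagonal.
\begin{itemize}
\item[i)] A line bundle descends to the good moduli space if the stabilizers of the closed points act trivially on it \cite[Thm. 10.3]{alper}.
\item[ii)] \'Etale locally on the good moduli space, the stack is the quotient of an affine scheme by the reductive stabilizer of a closed point \cite[Thm. 4.12]{ahr}.
\item[iii)] (Luna's fundamental lemma) Suppose that a representable \'etale morphism of such stacks sends a closed point $p$ to a closed point and is bijective on the stabilizer of $p$. Then, over a neighborhood of the image of $p$, it is the base change of an \'etale morphism of good moduli spaces (\cite[Thm. 6.10]{alperlocal}, \cite{rydh}).
\end{itemize}

\section{The moduli stack of generalized cubic fourfolds}\label{sectgeneralized}

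Let $P$ be the set of triples $p=(\epsilon,\tau,g)$ that define generalized cubic fourfolds. It is open in an affine space. Let $P_0\subset P$ be the divisor $\tau=0$. The graded ring defined by \eqref{eqX} is
\begin{equation}\label{eqR}
R_p=A[w]/(t-\tau,\ \tr x-3\epsilon w,\ z-g),
\end{equation}
where $t,x,w,y,z$ have degrees $0,1,1,2,3$. We write $X_p=\Proj R_p$ and $H$ for the class of $\calO(1)$.

For $p\in P_0$, let $V\subset J_0\oplus\bC$ be the variety $x^\#=0$ and put $c=g|_V$. The ring $R_p$ depends on $g$ only through $c$. In the Veronese case $\bP(V)$ is the Veronese surface. In the unigonal case it is the cone over a rational normal quartic, with vertex $x=0$.

\subsection{Singularities}

\begin{proposition}\label{propsing}
The rings $R_p$ are Gorenstein and form a flat family over $P$. For $p\in P_0$, the variety $X=X_p$ is an integral Fano fourfold of Gorenstein index two, with $-K_X=3H$ and $H^4=3$. Its singularities are as follows.
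\begin{itemize}
\item[i)] On the open set $x\ne0$ they are canonical, and they are the double suspensions of the singularities of $S$ on $v\ne0$.
\item[ii)] In the Veronese case, the locus $x=0$ is a projective plane of transversal $\frac14(1,1)$ singularities. In particular $X$ is klt.
\item[iii)] In the unigonal case, the locus $x=0$ is a divisor. Along it the index one cover of $X$ has normal crossings and pinch points, except at one point, where $X$ is the cone $\{y\in J\mid\det y=\tr y^\#=0\}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $p\in P_0$ and $\widetilde X=\Spec R_p$. For $x=vv^T\ne0$, the space $J_x=\{y\mid xy=0\}$ is the symmetric square of the plane $v^\perp$. On it we have $y^\#=q_x(y)\,x$, where $q_x$ is a non-degenerate quadratic form, the discriminant. Hence, over the smooth threefold $V\cap\{x\ne0\}$, the scheme $\widetilde X$ is the bundle of affine quadrics
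\begin{equation}\label{eqquadric}
q_x(y)=c(u),\qquad y\in J_x.
\end{equation}
This part is integral of dimension five. It is canonical, since the fibers have at worst a node. This proves i).

On the locus $x=0$ the matrix $y$ has rank at most one. So this locus has dimension three in the Veronese case and four in the unigonal case. Therefore $\dim R_p=5$ for all $p\in P$. As $A[w]$ is Gorenstein of dimension eight, the equations \eqref{eqR} form a regular sequence, and the family is flat with Gorenstein fibers. It follows that $R_p$ is a domain for $p\in P_0$. It also follows that $R_p$ has the Hilbert series of a cubic, so its canonical module is $R_p(-3)$. The action of $\Gm$ on $\widetilde X\setminus0$ is free except along $u=0$, which has codimension two and stabilizer $\mu_2$. This gives the statements on $K_X$ and $H$.

Next consider a point with $x=0$ and $y\neq0$. We may assume $y_{33}\ne0$. Let $x'$ be the upper left $2\times2$ block of $x$ and let $k=(y_{13},y_{23})^T/y_{33}$. Then $x',k,y_{33},z$ are coordinates on $C$, and
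$$t=\det x'/y_{33},\qquad \tr x\equiv\tr\big(x'(I+kk^T)\big)\mod t.$$
Modulo $t$ the matrix $x$ does not depend on $z$, so the equation $z=g$ eliminates $z$. In the Veronese case, $\tr x=3\epsilon w$ eliminates $w$, and only $\det x'=0$ remains. Setting $y_{33}=1$ and dividing by $x'\mapsto-x'$ gives ii). In the unigonal case we are left with $\det x'=\tr(x'(I+kk^T))=0$. The matrix $I+kk^T$ is never zero, and its determinant $1+k^Tk$ defines a smooth curve. So it is locally congruent to $\mathrm{diag}(1,-d)$, where $d$ is a unit or a local coordinate. The equations become $x_{12}^2=d\,x_{22}^2$.

There remains the point $x=y=0$, $w=1$ of the unigonal case. There $z\ne0$, so $y$ and $z$ are coordinates on $C$, with $x=y^\#/z$ and $t=\det y/z^2$. The equation $z=g$ eliminates $w$, and we get the cone in iii). It is the cone over a $(2,3)$ complete intersection in $\bP^5$. This threefold is slc by what we have already shown, and its anticanonical class is $\calO(1)$. Hence the cone is slc \cite[Lemma 3.1]{kollarsing}.
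\end{proof}

\subsection{Deformations}

\begin{proposition}\label{propversal}
At every $p\in P$, the family \eqref{eqR} is a versal deformation of the graded ring $R_p$.
\end{proposition}
\begin{proof}
Since $P$ is smooth, it is enough to show that every first order graded deformation comes from a tangent vector to $P$. This is clear for a cubic, so let $\tau=0$. Starting from Lemma \ref{lemmabott} and dividing by the three members of the regular sequence in turn, we get $T^1(A[w],R_p)=0$. By the transitivity sequence for $\bC\to A[w]\to R_p$, every first order graded deformation is obtained by perturbing the three equations \eqref{eqR} by elements of degrees $0$, $1$ and $3$.

The first perturbation is a variation of $\tau$. The second is a variation of $\epsilon$ plus a linear form in $x_0$. The linear form is removed by an infinitesimal element of $\SL(3)$, at the cost of changing $g$. The third is a variation of $g$ plus a term $\tr(yn)$, where $n$ is a symmetric matrix of linear forms in $u$. Formula \eqref{eqfield} with this $n$ defines a derivation of $A[w]$ of degree zero, killing $w$. Modulo $t$, it kills the first two equations and sends the third to $\tr(yn)$. So this term gives a trivial deformation.
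\end{proof}

Consider the stack of flat families of graded algebras whose geometric fibers have the form $R_p$, and let $\fG$ be its rigidification by the group $\Gm$ that defines the grading.

\begin{corollary}\label{corstack}
The stack $\fG$ is algebraic, of finite type with affine diagonal, smooth and irreducible of dimension $20$. The fourfolds that are not cubics form a smooth irreducible divisor $\fH\subset\fG$. The locus of Fano fourfolds in $\fG$ is an open substack of the moduli stack of all Fano fourfolds.
\end{corollary}
\begin{proof}
The isomorphisms between two families form an affine scheme of finite presentation over the base. By Proposition \ref{propversal}, $P\to\fG$ is a smooth surjection. The divisor $P_0$ is the locus where $R_p$ is not generated in degree one, so it descends to $\fG$. This proves the first two statements.

The last is standard at a cubic, so let $p\in P_0$. The stack of index one covers of $X_p$ is $[(\Spec R_p\setminus0)/\Gm]$. Since $R_p$ has depth five, $H^1(\calO(m))=H^2(\calO(m))=0$ for all $m$. So in any deformation of this stack, $\calO(1)$ extends uniquely and the sections of its powers extend. Thus the $\bQ$-Gorenstein deformations of $X_p$ are the graded deformations of $R_p$. It remains to see that isomorphisms of fourfolds preserve $H$. As $3H=-K_X$, it suffices to show that every $3$-torsion line bundle is trivial. Such a bundle deforms to the trivial bundle on a smooth cubic. By semicontinuity both it and its inverse have a non-zero section, and $X_p$ is integral.
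\end{proof}

\subsection{Isomorphisms and slices}\label{sectslices}

\begin{lemma}\label{lemmaisom}
Up to the grading, every isomorphism between two fourfolds of Veronese type, or two of unigonal type, is a composition of the following substitutions:
\begin{itemize}
\item[i)] the action on $(x,y)$ of an element of $\SL(3)$, or of $\SO(3)$ in the unigonal case;
\item[ii)] in the unigonal case, $w\mapsto\nu w+\ell(x)$, with $\nu\in\bC^*$ and $\ell$ linear;
\item[iii)] $y\mapsto\mu y$ with $\mu\in\bC^*$, which multiplies $c$ by $\mu^2$.
\end{itemize}
Fourfolds of different types are not isomorphic.
\end{lemma}
\begin{proof}
The subring of $R_p$ generated in degree one is the coordinate ring of $V$, which determines the type. The linear automorphisms of $V$ are generated by i), ii) and the scalars. So we may assume that the isomorphism is the identity on $u$. It then has the form $y\mapsto L(y)+Q(u)$, with $L$ a linear endomorphism of $J$ and $Q$ quadratic. For general $u\in V$ it maps one quadric \eqref{eqquadric} onto another. It therefore preserves their affine span $J_x$ and their center $0$. Hence $Q=0$ on $V$ and $L(J_x)=J_x$. For $x=vv^T$ and $\bar x=\bar v\bar v^T$, the line $J_x\cap J_{\bar x}$ is spanned by $(v\times\bar v)(v\times\bar v)^T$. In both cases this is a general matrix of rank one. So all matrices of rank one are eigenvectors of $L$, and $L$ is a scalar.
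\end{proof}

We now define two subfamilies $N_i=N_i'\oplus N_i''$ of $P$. Each is a representation of a group $G_i$ that acts by isomorphisms of fourfolds.

\smallskip

{\it The first slice.} Take $\epsilon=1$ and use $x$ in place of $u$. Let $N_1'$ be the $\tau$-line. Let $g$ range over the $\SL(3)$-invariant complement $N_1''$ to the cubics vanishing on $V$; this is the space of ternary sextics. The group is $G_1=\PGL(3)\times\Gm$, where $s\in\Gm$ acts by $y\mapsto sy$. Its weights on $(\tau;g)$ are $(-1;2)$.

\smallskip

{\it The second slice.} Let $N_2'$ be the $(\epsilon,\tau)$-plane and $g=w^3+a(x_0)w+b(x_0)$. Here $a$ and $b$ range over the $\SO(3)$-invariant complements to the ideal of the quartic curve $x_0^\#=0$. Thus $N_2''$ is the space of pairs of binary forms of degrees $8$ and $12$. The group is $G_2=\SO(3)\times\Gm$, where $s$ acts by $(w,y)\mapsto(s^2w,s^3y)$. Its weights on $(\epsilon,\tau;a,b)$ are $(-2,-3;4,6)$.

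\smallskip

Both families lie in $P$, because $\det x$ vanishes on the Veronese surface and $\det x_0$ on the quartic curve, so that neither lies in the chosen complement. We obtain morphisms $\psi_i:[N_i/G_i]\to\fG$. The sets $\psi_1(N_1'')$ and $\psi_2(N_2'')$ consist of all fourfolds of Veronese and of unigonal type respectively. The set $\psi_1(N_1'\setminus0)$ is the determinantal cubic. For $(\epsilon,\tau)\in N_2'$ with $\tau\ne0$ we get
\begin{equation}\label{eqpencil}
f=\det(x_0+\epsilon wI)-\tau^2w^3,
\end{equation}
which is the point $(\epsilon:\epsilon^3-\tau^2)$ of \eqref{eqchi}. Hence $\psi_2(N_2'\setminus0)$ consists of the closed orbits over $\chi\setminus\omega$, together with the fourfold of Veronese type whose sextic is a triple conic.

\begin{proposition}\label{propslice}
The morphism $\psi_i$ is representable and \'etale at the origin. It is fully faithful on the $\bC$-points of $[(N_i'\cup N_i'')/G_i]$.
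\end{proposition}
\begin{proof}
An element of $G_i$ that acts on $u$ and $y$ through the grading is trivial, so $\psi_i$ is representable. At the origin, a first order variation of $g$ matters only through its restriction to $V$. For $i=1$, a variation of $\epsilon$ is undone by rescaling $w$. For $i=2$, the variations $w^3$ and $w^2\ell(x_0)$ of $g=w^3$ are undone by a change of $w$. By Proposition \ref{propversal}, $\psi_i$ is smooth at the origin. It is \'etale there because $\dim[N_1/G_1]=29-9$ and $\dim[N_2/G_2]=24-4$ both equal $20$.

Full faithfulness on $N_i''$ follows from Lemma \ref{lemmaisom}. For $i=2$, note that preserving the form $w^3+aw+b$ forces $\ell=0$ and $\nu^3=\mu^2$, that is, $(\nu,\mu)=(s^2,s^3)$ for a unique $s$. The automorphism group of the determinantal cubic is $\PGL(3)$, which settles $N_1'$. By Lemma \ref{lemmaisom}, the fourfold attached to the triple conic has automorphism group $\SO(3)\times\mu_2$. This is also the stabilizer of $(\epsilon,0)\in N_2'\setminus0$.

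It remains to consider the cubics \eqref{eqpencil}. At a singular point we have $x^\#=\sigma I$ with $\epsilon\sigma=\tau^2w^2$. So the singular locus is the quartic curve $x_0^\#=w=0$, together with at most the point $x_0=0$. An isomorphism between the cubics with parameters $(\epsilon,\tau)$ and $(\epsilon',\tau')$ preserves this curve. Up to $\SO(3)$ and scalars it is thus $(x_0,w)\mapsto(x_0+wm,\nu w)$ with $m\in J_0$, and
$$\det\big(x_0+w(m+\epsilon'\nu I)\big)-\tau'^2\nu^3w^3=\det(x_0+\epsilon wI)-\tau^2w^3 .$$
The terms linear in $w$ give $\tr\big(x_0^\#(m+(\epsilon'\nu-\epsilon)I)\big)=0$. The six entries of $x_0^\#$ are linearly independent, so $m=0$ and $\epsilon'\nu=\epsilon$. Then $\tau'^2\nu^3=\tau^2$. Hence the isomorphism comes from the unique $s$ with $s^2=\nu$ and $\tau'=s^{-3}\tau$.
\end{proof}

\section{The periods of generalized cubic fourfolds}\label{sectperiods}

On $\fG\setminus\fH$ the Hodge line bundle is generated by $\eta_f$. We extend it to a line bundle $\lambda$ on $\fG$ by declaring that $\tau\eta_f$ generates its pull-back to $P$. An automorphic form $\phi$ of weight $k$ with poles along $\calH_\infty$ defines a rational section of $\lambda^{\otimes k}$, given on $P$ by the function
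$$\phi_P=\phi(\tau\eta_f)=\tau^{-k}\Phi(f).$$
For $p\in P_0$, let $\eta_S$ be the generator of the dualizing sheaf of $S$ obtained as a residue from the two equations \eqref{eqS}. If $S$ has simple singularities, $\eta_S$ defines a point of $\calD^\bullet/\Gamma$ over $\calH_\infty/\Gamma$.

\begin{proposition}\label{propperiod}
\leavevmode
\begin{itemize}
\item[i)] The order of $\phi_P$ along $P_0$ equals the order of $\phi$ along $\calH_\infty$.
\item[ii)] For sufficiently divisible $k$, there is a constant $\kappa\ne0$ such that $\phi_P(p)=\kappa\,\phi(\eta_S)$ for all holomorphic $\phi$ of weight $k$ and all $p\in P_0$ of Type I.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\Pi\subset P$ be a small polydisc centered at a general point of $P_0$. The cubic $f=\det x-\tau^2g$ approaches the determinantal orbit in the normal direction $c$, and a general sextic has trivial stabilizer. So the map $\Pi\to\widehat\calM$ pulls the exceptional divisor back to $\tau^2=0$. By Theorem \ref{thmknown} iv), the birational map $\widehat\calM\dashrightarrow\calD/\Gamma$ sends this divisor dominantly to $\calH_\infty/\Gamma$. It is therefore an isomorphism at a general point of the divisor. Near a general point of $\calD_\delta$, the map $\calD\to\calD/\Gamma$ is the quotient by $-s_\delta$. Consequently the period map lifts to a holomorphic map $\eta':\Pi\to\calD^\bullet$ such that $\eta'\cdot\delta$ is $\tau$ times a unit. The lift marks the cubics with $\tau\ne0$, and the markings of the same cubic at $\tau$ and at $-\tau$ differ by $-s_\delta$.

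To compare $\eta'$ with $\eta_f$ we integrate over a cycle that survives in the limit, an idea taken from Looijenga \cite[\S\S4--5]{looijengacubic}. The form $\Omega/(\det x)^2$ pulls back to an invariant holomorphic volume form on $\{\det x=1\}=\SL(3)/\SO(3)$. Its integral over the compact real form $\SU(3)/\SO(3)$ is non-zero. Let $\gamma$ be the image of this cycle in $\bP^5$. For small $\tau$ it avoids the cubic $f=0$, and $\int_\gamma\Omega/f^2$ is a unit on $\Pi$. Through the residue and the marking, $\gamma$ defines a constant vector of $\Lambda_0\otimes\bC$. This vector is fixed by $-s_\delta$, so it is a multiple of $\delta$. Thus $\eta_f\cdot\delta$ is a unit on $\Pi$, and
$$\tau\eta_f=\frac{\tau\,(\eta_f\cdot\delta)}{\eta'\cdot\delta}\,\eta'$$
is a unit times $\eta'$. This proves i).

For ii), choose $k$ even and such that the holomorphic forms of weight $k$ have no common zero on $\calD$. At a general point of $P_0$, the limit of $\tau\eta_f$ is proportional to $\eta_S$, again by Theorem \ref{thmknown} iv). Hence the ratio $\kappa=\phi_P/\phi(\eta_S)$ does not depend on $\phi$. It is not identically zero, and it is holomorphic on the Type I locus of $P_0$. The complement of this locus in the affine space of all pairs $(\epsilon,g)$ has codimension at least two, so $\kappa$ is an entire function. The substitution $g\mapsto s^2g$ multiplies both $\eta_S$ and the limit of $\tau\eta_f$ by $s^{-1}$. The same is true of $(\epsilon,g)\mapsto(s\epsilon,g(x_0,sw))$. So $\kappa$ is invariant under both substitutions. By the first it does not depend on $g$, and then by the second it does not depend on $\epsilon$.
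\end{proof}

\begin{corollary}\label{corbase}
Let $X$ be a semistable cubic that does not lie over $\chi$, or a point of $\fH$ whose surface $S$ is Shah semistable. Then the holomorphic automorphic forms, viewed as sections of powers of $\lambda$, do not all vanish at $X$. The point of $(\calD/\Gamma)^*$ that they define lies in $\calD/\Gamma$ if and only if $X$ is of Type I. For $X\in\fH$ of Type I, it is the image of the period of $S$.
\end{corollary}
\begin{proof}
For cubics this is Theorem \ref{thmknown} ii). Otherwise, choose an arc in $P_0$ through $X$ along which $S$ is smoothed. Over this arc, the pull-back of the automorphic bundle of $(\calD/\Gamma)^*$ is the canonical extension of the Hodge bundle. The claims now follow from Theorem \ref{thmshah} ii) and Proposition \ref{propperiod}.
\end{proof}

The next statement is not used later. It shows that the point attached to $X$ deserves to be called its period.

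\begin{proposition}\label{propcohomology}
Let $X\in\fH$ be of Type I. For every smoothing of $X$ in $\fG$, the image of the specialization map $H^4(X,\bC)\to H^4_{\lim}$ contains $H^{3,1}_{\lim}$. If $X$ is of Veronese type and $S$ is smooth, the specialization map is an isomorphism.
\end{proposition}
\begin{proof}
The universal cone over $P$ is cut out by $\tr x=3\epsilon w$ and $z=g(u)$ in the product of $C$ with the space of triples $(w,\epsilon,g)$. At the points over $X$, the cone $C$ is smooth and the two equations have independent differentials. Indeed, if $u\ne0$, the second equation can be solved for a coefficient of $g$, and the first has non-zero differential because $w\neq0$ or $x=vv^T\ne0$. If $u=0$, use the coordinates $x',k,y_{33},z$ from Proposition \ref{propsing}. So the universal family has quotient singularities along $X$.

By the local invariant cycle theorem \cite[6.2.9]{bbd}, $H^4(X,\bC)$ surjects onto the invariants of the local monodromy group. By Corollary \ref{corbase}, $\tau\eta_f$ extends near $X$ to a continuous map to $\calD^\bullet/\Gamma$. Since $\Gamma$ acts properly discontinuously, the local monodromy group fixes the limit vector, which spans $H^{3,1}_{\lim}$. The last statement holds because the Milnor fiber of $\frac14(1,1)$ is a rational homology ball.
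\end{proof}

\section{Proof of the main results}\label{sectproofs}

\subsection{Crossing a wall}
The following lemma is a simple case of the local variation of GIT of Alper--Fedorchuk--Smyth \cite{afs}, and we prove it directly. Fix $i\in\{1,2\}$ and drop it from the notation. Let $N''_{ss}\subset N''$ be the semistable locus for $\PGL(3)$ or $\SO(3)$, and put
$$N^+=(N'\setminus0)\times N'',\qquad N^-=N'\times N''_{ss}.$$

\begin{lemma}\label{lemmawall}
Let $\fX^+\subset\fG$ be an open substack with a proper good moduli space $\pi:\fX^+\to M^+$. Assume that $\fX^+$ is disjoint from $\psi(N'')$ and contains the $\bC$-points of $\psi(N'\setminus0)$ as closed points. Let $T\subset M^+$ be the image of these points and $\fU=\pi^{-1}(M^+\setminus T)$. Then
$$\fX=\fX^+\cup\psi(N'')\qquad\text{and}\qquad\fX^-=\fU\cup\psi(N''_{ss})$$
are open in $\fG$ and have proper good moduli spaces $M$ and $M^-$. The map $M^+\to M$ contracts $T$ to a point $o$. The maps $M^\pm\to M$ are isomorphisms away from $o$, and \'etale locally at $o$ they are the maps $N^\pm\gquot G\to N\gquot G$. A multiple of $-\fH$ descends to $M^-$ and is ample over $M$.
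\end{lemma}
\begin{proof}
Put $Q=N\gquot G$ and $Q^\pm=N^\pm\gquot G$. The fiber of $N\to Q$ over $0$ is the union of $N''$ and $N'\times(N''\setminus N''_{ss})$. Hence the projective morphisms $Q^\pm\to Q$ are isomorphisms away from $0$, and the fiber of $Q^+$ over $0$ is the weighted projective space $\bP(N')$. We replace $Q$ by an affine neighborhood of $0$, which we shrink as needed, and replace $N$, $N^\pm$ and $Q^\pm$ by its preimages.

By Proposition \ref{propslice} we may assume that $\psi$ is \'etale. We apply Luna's fundamental lemma at the points of $N'\setminus0$. Since $Q^+\to Q$ is proper, we may then assume that $\psi$ maps $[N^+/G]$ to $\fX^+$, and that this map is the base change of an \'etale map $e:Q^+\to M^+$. In particular, $\fX=\fX^+\cup\psi(N)$ is open. The restriction of $e$ to $\bP(N')$ is proper, unramified and injective, so it is an isomorphism onto $T$. Thus $\bP(N')$ is open and closed in $e^{-1}(T)$, and we may assume that it equals $e^{-1}(T)$. Together with the full faithfulness on $N''$, this shows that $\psi$ is an equivalence on $\bC$-points over $\fX\setminus\fU$.

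Glue $Q$ to $M^+\setminus T$ along the \'etale map $e:Q\setminus0\to M^+\setminus T$. The result is an algebraic space $M$, with an \'etale cover by $Q$ and $M^+\setminus T$. The stack $[N/G]\times_\fX[N/G]$ is the union of two open substacks, the diagonal and the preimage of $\fU$. So the maps $[N/G]\to M$ and $\fU\to M$ descend to a map $\fX\to M$. The induced map $[N/G]\to\fX\times_MQ$ is \'etale and an equivalence on $\bC$-points, hence an isomorphism. Therefore $\fX\to M$ is a good moduli space, and $M^+\to M$ pulls back to $Q^+\to Q$. In particular $M^+\to M$ is proper and surjective, so $M$ is proper.

Finally, $\psi^{-1}(\fX^-)=N^-$. Since $\tau$ is a coordinate on $N'$, this is the semistable locus for $\calO(-\fH)$. So $\fX^-$ is open, and its good moduli space is the relative $\Proj$ of the direct image on $M$ of $\bigoplus_{m\ge0}\calO(-m\fH)$.
\end{proof}

\subsection{The two walls}\label{sectwalls}
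Put $L_\beta=\lambda+\beta\fH$. On $N_1$ the generator $\eta_f$ of $L_1$ is $G_1$-invariant. On $N_2$, an element $s\in\Gm$ multiplies $\eta_f$ by $s^2$ and $\tau$ by $s^{-3}$. So the generator $\tau^2\eta_f^3$ of $3L_{1/3}$ is $G_2$-invariant. Thus
\begin{equation}\label{eqtrivial}
\psi_1^*L_1\ \text{ and }\ \psi_2^*(3L_{1/3})\ \text{ are trivial.}
\end{equation}

\begin{table}[htb]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|l|l|}
\hline
$\beta$ & Cubics & Veronese type & Unigonal type\\
\hline\hline
$1$ & semistable & all & none\\
\hline
$\frac13<\beta<1$ & semistable, not over $\omega$ & $c$ semistable & none\\
\hline
$\frac13$ & semistable, not over $\omega$ & $c$ semistable & all\\
\hline
$0<\beta<\frac13$ & semistable, not over $\chi$ & $S$ Shah semistable & $S$ Shah semistable\\
\hline
\end{tabular}
\vspace{0.1cm}
\caption{The members of $\fG(\beta)$}\label{tablewalls}
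\end{table}

We first apply Lemma \ref{lemmawall} with $i=1$ to the stack of semistable cubics. Here $T=\{\omega\}$, so $M=\overline\calM$ by normality. The stacks $\fX$ and $\fX^-$ are the first two rows of Table \ref{tablewalls}. The quotient $N_1\gquot\Gm$ is the Luna slice at $\det x$, with coordinate $\tau^2g$, and $(N_1'\times(N_1''\setminus0))/\Gm$ is its blow-up at the origin. Hence $M^-=\widehat\calM$. By \eqref{eqtrivial}, $L_1$ descends to the GIT polarization of $\overline\calM$. So $L_\beta$ is ample on $\widehat\calM$ for $\beta$ slightly smaller than $1$.

We then apply the lemma with $i=2$ to the stack in the second row. The cubics over $\chi\setminus\omega$ with closed orbit are closed points of this stack. So is the fourfold attached to the triple conic, because the triple conic has closed orbit among semistable sextics. The hypotheses therefore hold, and $T$ is the strict transform of $\chi$. The stacks $\fX$ and $\fX^-$ are the last two rows of the table. From now on $M$ and $M^-$ denote their good moduli spaces.

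\begin{lemma}\label{lemmaample}
The class $L_\beta$ is ample on $\widehat\calM$ for $\frac13<\beta<1$, on $M$ for $\beta=\frac13$, and on $M^-$ for $0<\beta<\frac13$. The automorphic forms define a morphism $\calP:M^-\to(\calD/\Gamma)^*$.
\end{lemma}
\begin{proof}
By \eqref{eqtrivial} and \S\ref{sectgms} i), $L_{1/3}$ descends to $M$ as a $\bQ$-line bundle. In particular it has degree zero on $T$. On $\widehat\calM$, it is a positive combination of an ample class and of $\lambda$. By Corollary \ref{corbase}, the stable base locus of $\lambda$ is contained in the curve $T$. So $L_{1/3}$ is nef on $\widehat\calM$, and it is big on every subvariety not contained in $T$. By the Nakai--Moishezon criterion for algebraic spaces \cite[Thm. 3.11]{kollarproj}, it is ample on $M$. The claim for $\widehat\calM$ follows by convexity.

By Lemma \ref{lemmawall}, $L_\beta$ is ample on $M^-$ for $\beta$ slightly smaller than $\frac13$. By Corollary \ref{corbase}, the holomorphic automorphic forms have no common zero on $M^-$. So they define $\calP$, the class $\lambda$ is nef on $M^-$, and we conclude by convexity again.
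\end{proof}

\subsection{Proof of Theorem \ref{mainthm1}}
The fourfolds of Type I all occur in the last row of Table \ref{tablewalls}. By Corollary \ref{corbase}, they form the preimage there of $\calD/\Gamma$. Hence $\fF$ is open in $\fG$, and its good moduli space $\calF=\calP^{-1}(\calD/\Gamma)$ is proper over $\calD/\Gamma$. By Corollary \ref{corstack}, $\fF$ is smooth and open in the stack of Fano fourfolds. Cubics with simple singularities are stable, and so are the data $c$ and $(a,b)$ of Type I. By Proposition \ref{propslice}, all stabilizers in $\fF$ are thus finite. By \S\ref{sectgms} ii), $\fF$ is a separated Deligne--Mumford stack with coarse moduli space $\calF$.

The map $\calP:\calF\to\calD/\Gamma$ is proper and birational. It is injective on the cubics, which it maps to the complement of $\calH_\infty/\Gamma$. By Proposition \ref{propslice} and Theorem \ref{thmshah}, the other points of $\calF$ correspond bijectively to the degree two K3 surfaces. On these points $\calP$ is the period map for K3 surfaces followed by a finite map onto $\calH_\infty/\Gamma$. By the Torelli theorem for K3 surfaces, $\calP$ has finite fibers. As $\calD/\Gamma$ is normal, $\calP$ is an isomorphism.

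Finally, suppose that two distinct hyperplanes $\calD_\delta$ and $\calD_{\delta'}$ meet. Then, up to $\Gamma$, both long roots lie in the summand $A_2$ of $\Lambda_0$ \cite[Lemma 1.2]{looijengacubic}. The intersection is cut out in $\calD_\delta$ by the generator of the summand $A_1$ of $\delta^\perp$. This is the irreducible divisor of unigonal K3 surfaces. \qed

\subsection{Proof of Theorem \ref{mainthm2}}
Let $0<\beta\le1$. By \S\ref{sectwalls}, $\fG(\beta)$ has a projective good moduli space on which $L_\beta$ is ample. In codimension one, the smooth stack $\fG(\beta)$ consists of the cubics with simple singularities and the general point of $\fH$. By Theorem \ref{thmknown} i) and Proposition \ref{propperiod} i), the sections of $kL_\beta$ are the automorphic forms of weight $k$ with poles of order at most $\beta k$ along $\calH_\infty$. So the good moduli space is $\calM(\beta)$, and i) and ii) were shown in \S\ref{sectwalls}.

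The complement of $\calF$ in $M^-$ consists of a subset of $\overline\calM\setminus\calM$ and a proper closed subset of the divisor $\fH$. It has codimension at least two, so $\calP:M^-\to(\calD/\Gamma)^*$ is small. Since $\lambda$ is pulled back from $(\calD/\Gamma)^*$ and $\lambda+\beta\fH$ is ample for $0<\beta<\frac13$, the divisor $\fH$ is $\bQ$-Cartier and relatively ample. This proves iii). \qed

\section{Degenerations with Wahl singularities}\label{sectwahl}

\subsection{Proof of Theorem \ref{mainthm3}}
Let $\calX\to\Delta$ be the smoothing, with parameter $t$ and central fiber $X$. The Wahl singularities of $X$ form a smooth surface $\Sigma$, with connected components $\Sigma_1,\dots,\Sigma_r$. Near a point of $\Sigma$, the index one cover of $X$ is $\bC^2\times\{\xi_1\xi_2=\xi_3^n\}$. By \cite[\S3]{ksb}, that of $\calX$ is $\xi_1\xi_2-\xi_3^n=\alpha$, where $\alpha$ is a function on $\bC^2\times\Delta$. The zeros of $\alpha$ give singular points of the fibers, so $\alpha$ is a power of $t$ times a unit. After rescaling the $\xi_j$, the equation becomes
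\begin{equation}\label{eqwahl}
\xi_1\xi_2-\xi_3^n=t^m.
\end{equation}

Since $X$ is irreducible, the hyperplane class of the cubics extends to a Weil divisor $H$ on $\calX$ with $3H\sim-K_\calX$. The index one covers of $\calX$ are hypersurfaces that are smooth in codimension two. By Grothendieck's purity theorem their local class groups have no torsion, so $H$ is Cartier on them. We also write $H$ for the restriction to $X$, so that $H^4=3$. Line bundles on $X$ extend to $\calX$ because $H^2(X,\calO_X)=0$, and it follows that $X$ has Picard number one. If $r=0$, then $H$ is Cartier and $X$ is a cubic by Fujita's classification of del Pezzo varieties with rational Gorenstein singularities \cite{fujita}. We assume from now on that $r\geq1$.

\begin{lemma}\label{lemmaplane}
Each $\Sigma_i$ is a projective plane on which $H$ has degree one. Along it $n=2$, and the orbifold normal bundle $\calE$ of $\Sigma_i$ has $c_1(\calE)=0$.
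\end{lemma}
\begin{proof}
Let $\calI=(\xi_1,\xi_2,\xi_3)$ be the ideal of the fixed locus of $\mu_n$ on \eqref{eqwahl}. Then $\calV=\calI/(\calI^2+t\calI)$ is the conormal bundle of $\Sigma_i$ in the index one cover of $X$. The quadratic part of $\xi_1\xi_2-\xi_3^n$ spans a line subbundle of $\Sym^2\calV$. In orbifold coordinates $\theta_1,\theta_2$ we have $(\xi_1,\xi_2,\xi_3)=(\theta_1^n,\theta_2^n,\theta_1\theta_2)$, so this line bundle is $(\det\calE)^{-n}$. By \eqref{eqwahl}, it is generated by the class of the global function $t^m$ in $\calI^2/(\calI^3+t\calI^2)=\Sym^2\calV$. Hence $c_1(\calE)=0$ rationally, and adjunction gives $-K_{\Sigma_i}\equiv3H$. The group $\mu_n$ acts faithfully on $\det\calE$, so a twist of $H$ by a power of $\det\calE$ is a line bundle on $\Sigma_i$ itself. Thus $\Sigma_i$ is a del Pezzo surface of index three, that is, a plane.

Near $\Sigma_i$ the variety $X$ is a rational homology manifold. So $\Sigma_i$ has a class $\sigma\in H^4(X,\bQ)$ of type $(2,2)$. We have $\sigma H^2=1$, and $\sigma^2$ is a positive multiple of $c_2(\calE)$. The class $3\sigma-H^2$ specializes to a monodromy invariant rational class in $F^2$ of the limit mixed Hodge structure on primitive cohomology. The Hodge--Riemann relations for this polarized structure give $0\le(3\sigma-H^2)^2=9\sigma^2-3$. Hence $c_2(\calE)>0$. If $n\ge3$, the characters $1$ and $na-1$ of $\mu_{n^2}$ are distinct. Then $\calE$ is a sum of two line bundles of opposite degrees, and $c_2(\calE)\le0$. So $n=2$.
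\end{proof}

In particular $2H$ is Cartier. Let $Y\to X$ be the blow-up of $\Sigma$, and $E=\sum E_i$ the exceptional divisor, a $\bP^1$-bundle over $\Sigma$. The singularities of $Y$ are isolated rational hypersurface singularities. We have $K_Y=-3H-\frac12E$, and $c_1(\calE)=0$ gives $E|_E\equiv2K_{E/\Sigma}$. The classes $H,E_1,\dots,E_r$ span $N^1(Y)$, and
\begin{equation}\label{eqnumbers}
H^4=3,\qquad H^3E_i=0,\qquad H^2E_i^2=-4,\qquad HE_i^3=0.
\end{equation}
Consider the Cartier divisor $L=K_Y+4H=H-\frac12E$.

\begin{lemma}\label{lemmanef}
The divisor $L$ is nef.
\end{lemma}
\begin{proof}
Otherwise there is a $K_Y$-negative extremal ray on which $L$ is negative. Let $\varphi$ be its contraction. The class $H$ is positive on the ray, since $K_Y$ is positive on the curves contracted by $Y\to X$. So $D=dH-E$ vanishes on the ray for some $d>2$. Suppose that $\varphi$ contracts a prime divisor $F\equiv aH-\sum b_iE_i$ to a point. By \eqref{eqnumbers},
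$$0=DFH^2=3ad-4\textstyle\sum b_i,\qquad 0=DFHE_i=4a+4db_i .$$
These equations force $F\equiv0$, which is absurd. So the fibers of $\varphi$ have dimension at most two.

Let $\ell$ be a rational curve of minimal degree in the ray. Then $-K_Y\ell=4H\ell-L\ell\ge3$. Since $Y$ is a local complete intersection with isolated singularities, the usual lower bound on the deformations of $\ell$ holds \cite[II.1.3]{kollarrational}. Hence so does the Ionescu--Wi\'sniewski inequality \cite[IV.2.6]{kollarrational}. It says that the dimension of the locus covered by these deformations, plus that of the locus covered by those through a given point, is at least $3-K_Y\ell\geq6$. We conclude that $-K_Y\ell=3$ and that $\varphi$ maps $Y$ onto a surface. Then $H\ell=\frac12$ and $L\ell=-1$, so $d=6$. Now $0=D^3H=648-72r$ gives $r=9$. On the other hand, some $E_i$ is $\varphi$-ample. Any other $E_j$ contains a curve contracted by $\varphi$, and therefore meets $E_i$. This contradicts the fact that the $E_j$ are disjoint.
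\end{proof}

We can now identify $X$. Since $L$ is nef, $0\le L^3H=3-3r$. So $r=1$, $L^3H=0$ and $L^2H^2=2$. By the base point free theorem, $L$ is the pull-back of an ample line bundle $L_B$ under a fibration $\varphi:Y\to B$ onto a normal surface. As $Y$ has Picard number two, $H$ is $\varphi$-ample. A general fiber $F$ is smooth, and $-K_F$ is twice the ample Cartier divisor $2H|_F$. So $F$ is a quadric surface, $(2H)^2F=2$, and $L_B^2=4$.

The divisor $E=2H-2L$ meets $F$ in a conic, and $-K_E=(2H+L)|_E$ is ample. Thus $E$ is a smooth Fano threefold of Picard number two, and $E\to B$ is a conic bundle. It follows that $B\cong\bP^2$ and $L_B=\calO(2)$. If $h$ and $h'$ are the pull-backs to $E$ of the classes of lines in $\Sigma$ and $B$, then $-K_E=2(h+h')$. The only Fano threefold of index two with two such fibrations is the flag variety (see \cite{ip} for both facts). Since $E|_E=2h-4h'$, we get $\varphi_*\calO_E(jE)=\Sym^{2j}\Omega_B$ for $j\geq0$.

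Let $\calR=\bigoplus_{j\ge0}\varphi_*\calO_Y(jE)$, and let $e\in\calR_1$ be the equation of $E$. By Kawamata--Viehweg vanishing, $R^1\varphi_*\calO_Y(jE)=0$ for $j\geq0$. Therefore $\calR/e\calR=\bigoplus\Sym^{2j}\Omega_B$. This is the symmetric algebra of $\Sym^2\Omega_B$ modulo one quadric, the discriminant $q:\Sym^2T_B\to\calO(6)$. Hence $Y\setminus E=\Spec_B\calR/(e-1)$ is a bundle of quadrics with leading term $q$, inside an affine bundle under $\Sym^2T_B$. Since $q$ is non-degenerate, the centers of the quadrics form a section of the affine bundle. We obtain
$$X\setminus\Sigma\cong\{y\in\Sym^2T_{\bP^2}\mid q(y)=c\}$$
for some sextic $c$.

Let $X'$ be the fourfold of Veronese type with sextic $c$. Since $y$ has degree four in $v$, the spaces $J_x$ in \eqref{eqquadric} form the bundle $\Sym^2(\Omega_{\bP^2}(1))\otimes\calO(4)=\Sym^2T_{\bP^2}$. So the variety above is also the open set $x\ne0$ of $X'$. The normal Fano varieties $X$ and $X'$ are thus isomorphic outside codimension two. They have the same anticanonical ring, so $X\cong X'$. The last statement of the theorem follows from Proposition \ref{propsing}. \qed

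\begin{remark}
Some restriction on the singularities is needed. Let $q_2$ and $q_3$ be general forms of degrees two and three in $u_1,\dots,u_5$. Consider the complete intersection $u_6^2-q_2=\tau y$, $u_6y=q_3$ in $\bP(1^6,2)$. For $\tau\ne0$ it is isomorphic to the cubic $\tau^2u_6^3-u_6q_2-q_3$, which tends to a nodal cubic. For $\tau=0$ it is a second Fano limit of the same family, whose only singularity is the quotient of a node by $\pm1$.
\end{remark}

\subsection{Two complements}
We first show that the non-normal fourfolds in Theorem \ref{mainthm1} are determined by the normal ones.

\begin{proposition}\label{propforced}
Let $\calX\to B$ be a family of Fano fourfolds over a smooth variety, whose general fiber is a smooth cubic. Assume that the period map extends to $B\to\calD/\Gamma$, and that outside a closed subset of codimension two the fibers have only simple and Wahl singularities. Then the family is pulled back from $\fF$. In particular, a fiber whose period lies on two hyperplanes of $\calH_\infty$ is not normal.
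\end{proposition}
\begin{proof}
By Theorem \ref{mainthm3}, outside codimension two the family is given by a map to $\fF$. By Theorem \ref{mainthm1}, the induced map to $\calF$ extends to $B$. \'Etale locally on $\calF$, the stack $\fF$ is the quotient of an affine scheme by a finite group. The corresponding torsor extends over $B$ by the purity of the branch locus, and its map to the affine scheme extends by normality. This gives a map $B\to\fF$. The resulting family agrees with $\calX$ outside codimension two. So the two families have the same relative anticanonical ring, and they are isomorphic.
\end{proof}

Finally, we show that Theorem \ref{mainthm2} stops at the right place.

\begin{proposition}\label{propnobb}
Let $0<\beta<\frac13$, and let $\fX$ be a stack of finite type with affine diagonal that contains $\fG(\beta)$ as an open substack. Assume that every stabilizer of $\fX$ acts faithfully on an integral fourfold. Then the period map does not extend to a good moduli space $\fX\to(\calD/\Gamma)^*$.
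\end{proposition}
\begin{proof}
Suppose that it does. By \S\ref{sectgms} ii), the fiber through the toric cubic $\zeta$ is $[Z/G]$, where $Z$ is affine and $G$ is the reductive stabilizer of the unique closed point of the fiber. By assumption $G$ has rank at most four. The automorphism group of $\zeta$ contains a four-dimensional torus, which is therefore a maximal torus of $G$. A point fixed by a maximal torus has closed orbit, so $\zeta$ is the closed point. Every point of the fiber then specializes to $\zeta$. Hence the fiber of $\calM(\beta)\to(\calD/\Gamma)^*$ through $\zeta$ is a single point. But $\zeta$ lies on a three-dimensional boundary component by Theorem \ref{thmknown} iii), and this component maps into the one-dimensional Baily--Borel boundary. This is a contradiction.
\end{proof}

\end{document}
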